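\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,linkcolor=blue,colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\e}{\epsilon}
\numberwithin{equation}{section}

\title[Sharp Sobolev inequalities without curvature bounds]{Sharp Sobolev inequalities on Riemannian manifolds with positive injectivity radius and no curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$ and $\frac{n+1}2\le p<n$. We prove that the optimal Sobolev inequality for $W^{1,p}(M)$, with the Euclidean constant and with $p$-th powers of the norms, holds on every complete $n$-manifold with positive injectivity radius. No curvature assumption is made. The proof shows that the Euclidean inequality itself holds on every open set of diameter smaller than the injectivity radius, hence on every complete simply connected manifold without conjugate points. Both statements are false for every $p<\frac{n+1}2$.
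\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Throughout, $(M,g)$ is a smooth, complete, connected Riemannian manifold of dimension $n$, without boundary, compact or not. Its injectivity radius is $\inj(M)\in[0,\infty]$. For $1\le p<n$ we put $q=\frac{np}{n-p}$, and $K(n,p)$ is the best constant in $\|u\|_q\le K\|\nabla u\|_p$ on $\R^n$ (see \cite{aubin}, \cite{talenti}). We will prove:

\begin{theorem}\label{main}
Let $n\ge3$ and $\frac{n+1}2\le p<n$. There is $B=B(n,p)$ such that, if $\inj(M)\ge i_0>0$, then
\begin{equation}\label{eq:main}
\|u\|_q^p\le K(n,p)^p\|\nabla u\|_p^p+B\,i_0^{-p}\|u\|_p^p,\qquad u\in W^{1,p}(M).
\end{equation}
\end{theorem}

Theorem \ref{main} comes from a local statement which has no remainder term at all.

\begin{theorem}\label{local}
Let $n\ge3$ and $\frac{n+1}2\le p<n$. If $\Omega\subseteq M$ is open and $\diam\Omega<\inj(M)$, then
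\begin{equation}\label{eq:eucl}
\|u\|_q\le K(n,p)\|\nabla u\|_p,\qquad u\in W^{1,p}_0(\Omega).
\end{equation}
In particular, if $M$ is simply connected and has no conjugate points, then \eqref{eq:eucl} holds for all $u\in W^{1,p}(M)$.
\end{theorem}

The range of $p$ cannot be enlarged, even if one gives up the exact constant.

\begin{theorem}\label{counter}
Let $n\ge2$ and $1\le p<\frac{n+1}2$.

{\rm(a)} There is a complete metric without conjugate points on $\R^n$ for which \eqref{eq:eucl} fails for some compactly supported $u$.

{\rm(b)} There are a complete $n$-manifold with positive injectivity radius, and $A>K(n,p)$, such that $\|u\|_q\le A\|\nabla u\|_p+B\|u\|_p$ fails for every $B$.
\end{theorem}

These results belong to the first part of the AB program (see \cite{hebey-courant}), which asks on which manifolds there is $B$ with
\begin{equation}\label{Ipa}\tag{$I_p^a$}
\|u\|_q^a\le K(n,p)^a\|\nabla u\|_p^a+B\|u\|_p^a,\qquad u\in W^{1,p}(M).
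\end{equation}
The first constant can never be lowered, and the inequality gets stronger as $a$ increases. Thus for $n\ge 3$ and $0<a\le p$, Theorems \ref{main} and \ref{counter} say that \emph{a positive injectivity radius implies \eqref{Ipa} if and only if $p\ge\frac{n+1}2$}.

Earlier work on noncompact manifolds has always paired the condition $\inj(M)>0$ with a curvature bound. Hebey--Vaugon \cite{hebey-vaugon} obtained $I_2^2$ when the curvature tensor and its covariant derivative are bounded, and suggested that bounds on the Ricci curvature could be enough. Under the same hypotheses Aubin--Li \cite{aubin-li} proved $I_p^{\min\{p,2\}}$ for $1<p<n$, and larger powers for some $p$; for compact manifolds see also Druet \cite{druet}. With a lower Ricci bound, Hebey \cite{hebey-ajm} reached the constant $K(n,p)^p+\e$. The starting point of the present paper is the theorem of Morpurgo--Nardulli--Qin \cite{mnq}, that $I_p^1$ holds for $1\le p<n$ when the Ricci curvature is bounded. Morpurgo--Qin \cite{mq} then proved \eqref{Ipa} for $a<1$ under a lower Ricci bound. These two papers leave open the powers $a>1$ and $a=1$, respectively.

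For $p\ge\frac{n+1}2$ and $n\ge3$, Theorem \ref{main} gives all powers $a\le p$ and removes the curvature hypothesis. In particular the Hebey--Vaugon inequality $I_2^2$ holds on every complete three-manifold with positive injectivity radius. For $n\ge4$, by contrast, $I_2^2$ forces the scalar curvature to be bounded above (\cite{hebey-courant}, Proposition 5.1).

The proofs just quoted rest on charts in which the metric is uniformly close to the Euclidean one. In \cite{mnq} and \cite{mq} this leads to an almost Euclidean isoperimetric inequality for small volumes, and then to \eqref{Ipa} by symmetrization. Symmetrization also yields \eqref{eq:eucl} on Cartan--Hadamard manifolds, from the isoperimetric inequality recently obtained in all dimensions in \cite{openai} (see also \cite{adnr}). That route is closed here: by Theorem \ref{counter} with $p=1$, the Euclidean isoperimetric inequality may fail by a fixed factor for arbitrarily small volumes.

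Our substitute for the isoperimetric inequality is a sharp inequality for \emph{pairs} of nonnegative functions $y,b$ on $\Omega$, with $y$ compactly supported:
\begin{equation}\label{pair}
\int_\Omega y^n\,b\,d\mu\le c_n\bigg(\int_\Omega\big(|\nabla y|^2+b^2\big)^{\frac{n+1}4}d\mu\bigg)^2,\qquad c_n=\frac2{(n+1)|\Sp^n|}.
\end{equation}
On $\R^n$ equality holds for $y=(1+|x|^2)^{-1/2}$ and $b=y^3$. We prove \eqref{pair} in Section \ref{5}, by integrating over geodesics. The use of Santal\'o's formula together with the Berger--Kazdan inequality goes back to Croke \cite{croke}, who obtained in this way an isoperimetric inequality which is sharp on the hemisphere. What recovers the Euclidean constant is a one-dimensional inequality whose integrand has an exactly computable average over directions (Lemma \ref{dido}).

For $n=3$, $p=2$, inequality \eqref{eq:eucl} is a special case of \eqref{pair} (Remark \ref{n3}). For the other exponents the two inequalities have different extremals, and in Section \ref{4} we connect them by a deformation on weighted intervals. There we adapt a differential inequality technique of Bakry--Ledoux \cite{bakry-ledoux} and Ledoux \cite{ledoux}. The passage from Theorem \ref{local} to Theorem \ref{main} is in Section \ref{3}, and the examples are in Section \ref{6}.

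We do not know whether Theorems \ref{main} and \ref{local} hold for $n=2$ and $\frac32\le p<2$.

\section{Preliminaries}\label{2}

We write $\mu$ for the Riemannian measure, $B(x,r)$ for geodesic balls, $\omega_k=|\Sp^k|$, and $r'=\frac r{r-1}$. We also set
\[
P=\frac{n+1}2 .
\]

\medskip\noindent{\bf Chords.} Let $\Omega$ be open with $\diam\Omega<\inj(M)$, and let $dv$ be the Liouville measure on its unit tangent bundle $S\Omega$. For $v\in S\Omega$ let $\gamma_v$ be the geodesic with initial velocity $v$, and let $I_v$ be the component of $\{t:\gamma_v(t)\in\Omega\}$ containing $0$. We call $\gamma_v|_{I_v}$ a \emph{chord}. Geodesic segments shorter than $\inj(M)$ are minimizing, so $|I_v|\le\diam\Omega$, and the closure of a chord contains no conjugate points.

Give the set $\mathcal C$ of chords the measure $d\gamma$ which is the image of $dv/|I_v|$. The invariance of $dv$ under the geodesic flow gives \emph{Santal\'o's formula}
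\begin{equation}\label{santalo}
\int_{S\Omega}H\,dv=\int_{\mathcal C}\Big(\int_\gamma H(\dot\gamma(t))\,dt\Big)d\gamma ,
\end{equation}
for $H$ nonnegative or integrable.

\medskip\noindent{\bf The Berger--Kazdan inequality} (\cite{bk}; see also \cite{besse}, Appendices D and E). Let $R(s)$, $0\le s\le\pi$, be a smooth family of symmetric $(n-1)\times(n-1)$ matrices. Let $A(s,\cdot)$ solve $A''+RA=0$, with $A=0$ and $A'=\mathrm{Id}$ at $s$. If $\det A(s,t)>0$ whenever $s<t$, then
\begin{equation}\label{BK}
\iint_{0<s<t<\pi}\det A(s,t)\,ds\,dt\ge\iint_{0<s<t<\pi}\sin^{n-1}(t-s)\,ds\,dt=\frac{\pi\,\omega_n}{2\,\omega_{n-1}}.
\end{equation}

\medskip\noindent{\bf Bliss's inequality} (\cite{bliss}). Let $1<r<s$ and $\alpha=\frac r{s-r}$. Among functions on $[0,\infty)$ with $\phi(0)=0$, the quotient
\begin{equation}\label{bliss}
\int_0^\infty|\phi|^s\psi^{-1-s/r'}d\psi\Big/\Big(\int_0^\infty|\phi_\psi|^rd\psi\Big)^{s/r}
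\end{equation}
is maximized by $U(\psi)=\psi\,(1+\psi^{1/\alpha})^{-\alpha}$. The maximum is expressed by Gamma functions, and is smooth in $(r,s)$.

\section{Sobolev inequalities: from balls to global}\label{3}

Without a lower Ricci bound the measure need not be doubling, and the usual uniform partitions of unity are not available. We localize a minimizer instead, in the spirit of \cite{aubin-li} and \cite{druet}.

\begin{theorem}\label{loc-glob}
Let $2\le p<n$, and suppose that \eqref{eq:eucl} holds for $\Omega=B(x,6)$, for every $x\in M$. Then $I_p^p$ holds on $M$, with a constant depending only on $n$ and $p$.
\end{theorem}

\begin{proof}
In this proof all constants depend only on $n$ and $p$. Put $\lambda_0=K(n,p)^{-p}$. Let $B\ge1$, and suppose that $\|\nabla u\|_p^p+B\|u\|_p^p<\lambda_0\|u\|_q^p$ for some $u\in C_c^\infty(M)$. Since $C_c^\infty(M)$ is dense in $W^{1,p}(M)$, it is enough to show that $B$ is bounded by a constant.

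Let $\Omega$ be a smooth bounded domain containing the support of this function, with $\Omega=M$ if $M$ is compact. The infimum $\lambda$ of $\|\nabla u\|_p^p+B\|u\|_p^p$ over $u\in W_0^{1,p}(\Omega)$, $\|u\|_q=1$, is smaller than $\lambda_0$. By the standard concentration-compactness argument (\cite{lions}; see also \cite{aubin-li}) it is attained by some $u\ge0$. This function solves $-\Delta_pu+Bu^{p-1}=\lambda u^{q-1}$ in $\Omega$, and it is bounded \cite{gv}. Extend it by zero. For $\zeta:M\to[0,1]$ Lipschitz, testing with $\zeta^pu$ gives
\begin{equation}\label{test}
\int\zeta^p|\nabla u|^p+p\int\zeta^{p-1}u|\nabla u|^{p-2}\langle\nabla u,\nabla\zeta\rangle+B\int\zeta^pu^p=\lambda\int\zeta^pu^q .
\end{equation}
In particular $\|\nabla u\|_p^p\le\lambda_0$ and $\|u\|_p^p\le\lambda_0/B$.

There are $\e_0,C_1>0$ such that
\begin{equation}\label{epsreg}
\int_{B(x,1)}u^q\le\e_0\quad\Longrightarrow\quad u\le C_1\ \text{ on }B(x,\tfrac12).
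\end{equation}
This is Moser's iteration, and we recall why it needs no volume bound. For $\zeta$ supported in $B(x,1)$ and $\beta\ge1$, testing with $\zeta^pu^{1+(\beta-1)p}$ and using \eqref{eq:eucl} gives
\[
\|\zeta u^\beta\|_q^p\le C\beta^p\int\big(|\nabla\zeta|^p+\zeta^pu^{q-p}\big)u^{\beta p}.
\]
For $\beta=q/p$ the last term is absorbed by H\"older's inequality, if $\e_0$ is small. This bounds $u^{q-p}$ in $L^s(B(x,\frac34))$ with $s=\frac qp\cdot\frac np>\frac np$. For any $\beta$ the last term can then be absorbed by interpolation between $L^p$ and $L^q$, at the cost of a power of $\beta$. Iterating from $\beta=q/p$ gives \eqref{epsreg}.

We may assume $B\ge2\lambda_0C_1^{q-p}$. Then $u\le C_1$ cannot hold on all of $M$, by \eqref{test} with $\zeta=1$. So there is $x_0$ with $\int_{B_1}u^q>\e_0$, where $B_r=B(x_0,r)$.

Since $p\ge2$, any two vectors satisfy
\[
|X+Y|^p\le|X|^p+p|X|^{p-2}\langle X,Y\rangle+C\big(|X|^{p-2}|Y|^2+|Y|^p\big).
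\]
Let $\zeta$ be $1$-Lipschitz and vanish outside $B_5$. Apply \eqref{eq:eucl} to $\zeta u$, and use this inequality, \eqref{test} and H\"older's inequality. We get
\begin{equation}\label{cut}
\lambda_0\|\zeta u\|_q^p\Big[1-\Big(\int_{\{\zeta>0\}}u^q\Big)^{\frac pn}\Big]+B\int\zeta^pu^p\le C\int_{\{\nabla\zeta\ne0\}}\big(|\nabla u|^{p-2}u^2+u^p\big).
\end{equation}
Both terms on the left are nonnegative, and the right-hand side is at most $CB^{-2/p}$.

First take $\zeta=1$ on $B_1$ and $\zeta=0$ outside $B_2$. Since $\|\zeta u\|_q^q>\e_0$, we find that $\int_{M\setminus B_2}u^q\le\e_0$ if $B$ is larger than a suitable constant, as we may assume. By \eqref{epsreg}, $\lambda u^{q-p}\le B/2$ outside $B_3$. Next use \eqref{test} with $\zeta=0$ on $B_3$ and $\zeta=1$ outside $B_4$. Young's inequality gives
\[
\int_{M\setminus B_4}\big(|\nabla u|^p+u^p\big)\le C\int_{B_4}u^p .
\]
Finally, \eqref{cut} with $\zeta=1$ on $B_4$ gives
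\[
B\int_{B_4}u^p\le C\int_{M\setminus B_4}\big(|\nabla u|^p+u^p\big)\le C\int_{B_4}u^p .
\]
The last integral is positive, so $B\le C$.
\end{proof}

\section{From the inequality for pairs to the Sobolev inequality}\label{4}

The geometry of $M$ plays no role in this section, whose aim is the following.

\begin{theorem}\label{pair-sob}
Let $n\ge3$ and let $\Omega\subsetneq M$ be open and bounded. Suppose that \eqref{pair} holds for all Lipschitz $y\ge0$ with compact support in $\Omega$ and all bounded Borel $b\ge0$. Then \eqref{eq:eucl} holds for $P\le p<n$.
\end{theorem}

\begin{rk}\label{n3}
For $n=3$, $p=2$ this is immediate. Take $y=|u|$ and $b=\lambda|u|^3$ in \eqref{pair}, with $3\lambda^2\|u\|_6^6=\|\nabla u\|_2^2$. The result is $\|u\|_6^6\le\frac{16}{27\pi^4}\|\nabla u\|_2^6$, and $\frac{16}{27\pi^4}=K(3,2)^6$.
\end{rk}

A \emph{weighted interval} is an interval $[0,L]$ with a measure $dm=a\,dx$, where $a$ is Borel and lies between two positive constants. We call it \emph{admissible} if
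\begin{equation}\label{pair1}
\int y^nb\,dm\le c_n\Big(\int\big(y'^2+b^2\big)^{P/2}dm\Big)^2
\end{equation}
for all Lipschitz $y\ge0$ with $y(0)=0$ and all bounded Borel $b\ge0$.

\begin{prop}\label{interval}
Let $n\ge3$ and $P\le p<n$. On an admissible interval,
\[
\|\phi\|_{L^q(m)}\le K(n,p)\|\phi'\|_{L^p(m)}
\]
for all Lipschitz $\phi$ with $\phi(0)=0$.
\end{prop}

To prove this we consider quotients
\begin{equation}\label{Q}
Q(\phi)=\int|\phi|^sdm\Big/\Big(\int|\phi'|^rw\,dx\Big)^{s/r},\qquad\phi(0)=0,\quad 1<r<s,
\end{equation}
along two families:

\smallskip
(I) $\frac{n+3}3\le r\le P$ and $s=nr'$. The integral in the denominator is $\int|\phi_\psi|^rd\psi$, where $d\psi=a^{-\frac2{n-1}}dx$. That is, $w=a^{\frac{2(r-1)}{n-1}}$.

(II) $P\le r<n$, $s=\frac{nr}{n-r}$ and $w=a$.

\smallskip\noindent
The two families agree at $r=P$, and (II) consists of the Sobolev quotients. Let $C=C(r)$ be the supremum of $Q$.

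The \emph{Euclidean model} is the half-line $\rho>0$ with $a=\omega_{n-1}\rho^{n-1}$, the functions now vanishing at $\rho=\infty$. Objects attached to it carry a subscript $0$. In the variable $\psi=\int_\rho^\infty w^{-1/(r-1)}d\rho$, its quotients are constant multiples of \eqref{bliss}. So $C_0(r)$ is smooth along each family, and it is attained by Bliss's function $U$. In family (II), $C_0(p)=K(n,p)^q$ by \cite{aubin}, \cite{talenti}. We will show that $C\le C_0$ at the start of (I), and that this inequality propagates as $r$ increases.

On a weighted interval $Q$ has a maximizer $\phi$, because $W^{1,r}$ embeds compactly in $C^0$. Replacing $\phi$ by $\int_0^x|\phi'|$ we may assume that it is nondecreasing, and we normalize it by $\int\phi'^rw\,dx=1$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
h:=w\,\phi'^{\,r-1}=\frac1C\int_x^L\phi^{s-1}dm .
\end{equation}
Hence $\phi$ is Lipschitz and strictly increasing, and we can regard $h$ as a strictly decreasing function of $t=\phi(x)\in[0,T]$, with $h(T)=0$. The images under $\phi$ of $\phi'^rw\,dx$ and $C^{-1}\phi^sdm$ are the probability measures
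\[
d\eta=h\,dt,\qquad d\nu=-t\,dh .
\]
For $\Phi\in C^1[0,T]$ with $\Phi(0)=0$, integration by parts and the inequality $Q(\Phi(\phi))\le C$ give
\begin{equation}\label{two}
\int\frac\Phi t\,d\nu=\int\Phi'\,d\eta,\qquad\int\Big|\frac\Phi t\Big|^sd\nu\le\Big(\int|\Phi'|^rd\eta\Big)^{s/r}.
\end{equation}
The identity also holds for $\Phi=t\log t$. Define the entropies
\[
H=\int\log(t\,h)\,d\eta,\qquad D=\int\log\frac{d\eta}{d\nu}\,d\eta,
\]
and let $H_0,D_0$ be the same quantities for the normalized maximizer of the model.

\begin{lemma}\label{entropy}
On any weighted interval, $H\ge H_0$ and $D\ge D_0$.
\end{lemma}

\begin{proof}
Put $\alpha=\frac r{s-r}$ and $N=\alpha s=(\alpha+1)r$. Let $z=\lambda t^{1/\alpha}$, with $\lambda>0$ chosen so that $\int z\,d\eta=\alpha/N$. In the model $z=U^{1/\alpha}\in(0,1)$ and $U_\psi=(1-z)^{1+\alpha}$. So, up to normalizing constants,
\begin{equation}\label{beta}
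d\eta_0=z^{\alpha-1}(1-z)^{N-\alpha-1}dz,\qquad d\nu_0=\frac z{1-z}\,d\eta_0 .
\end{equation}
For $c>c_*:=-1/z(T)$ let
\[
X(c)=\int(1+cz)^{-N}d\eta,\qquad Z(c)=\int(1+cz)^{-N}d\nu .
\]
In the model, $X_0=(1+c)^{-\alpha}$ and $Z_0=(1+c)^{-\alpha-1}$.

Use the identity in \eqref{two} with $\Phi=t(1+cz)^{-N}$. Use the inequality with $\Phi=t(1+cz)^{-\alpha}$, for which $\Phi'=(1+cz)^{-\alpha-1}$. This gives
\[
Z=X+\frac c\alpha X',\qquad Z\le X^{1+1/\alpha}.
\]
Write $X=(1+c\Lambda(c))^{-\alpha}$. Then $\Lambda$ is smooth, $\Lambda(0)=1$ by the choice of $\lambda$, and the two relations become
\begin{equation}\label{Lambda}
Z=(1+c\Lambda)^{-\alpha-1}(1-c^2\Lambda'),\qquad\Lambda'\ge0 .
\end{equation}
Thus $c\Lambda\ge c$, so that $X\le X_0$ for $c>\max\{c_*,-1\}$. Since $\phi$ is Lipschitz and $N>1$, we have $Z\to\infty$, and hence $X\to\infty$, as $c\downarrow c_*$. Therefore $c_*\le-1$, that is, $z\le1$.

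For $0<z<1$ we have
\begin{align*}
-\log z&=\int_0^\infty\big[(1+cz)^{-N}-(1+c)^{-N}\big]\frac{dc}c,\\
-\log(1-z)&=\int_{-1}^0\big[(1+cz)^{-N}-1\big](1+c)^{N-1}\frac{dc}{|c|}.
\end{align*}
The first is Frullani's integral, and the second follows by expanding in powers of $z$. Hence $X\le X_0$ implies
\begin{equation}\label{logs}
\begin{gathered}
\delta:=\int\log z\,d\eta-\int\log z\,d\eta_0=\int_0^\infty(X_0-X)\frac{dc}c\ge0,\\
\int\log(1-z)\,d\eta\ge\int\log(1-z)\,d\eta_0 .
\end{gathered}
\end{equation}

Now $th$ is the density of $\eta$ with respect to $dt/t=\alpha\,dz/z$. The density of $\eta_0$ with respect to this measure is $f_0=\mathrm{const}\cdot z^\alpha(1-z)^{N-\alpha-1}$, and both exponents are positive. Jensen's inequality and \eqref{logs} give $H\ge\int\log f_0\,d\eta\ge H_0$.

For the second entropy we first show that
\begin{equation}\label{intZ}
\int_0^\infty Z\,dc\le\frac{e^{-\delta}}\alpha=e^{-\delta}\int_0^\infty Z_0\,dc .
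\end{equation}
For $c\ge0$ let $S(c)=\int_0^cZ+\frac X{\alpha\Lambda}$. Then $S(0)=1/\alpha$, and $S\le c+\frac1{\alpha\Lambda}$ because $X,Z\le1$. From \eqref{Lambda},
\[
S'=-X\frac{\Lambda'}\Lambda\Big(c+\frac1{\alpha\Lambda}\Big)\le-X\frac{\Lambda'}\Lambda\,S .
\]
Next let $R(c)=\int_c^\infty(1+\xi)^{-\alpha}\,d\xi/\xi$. The function $R(c\Lambda(c))-R(c)$ tends to $0$ at $0$ and at $\infty$, and its derivative is $(X_0-X)/c-X\Lambda'/\Lambda$. So $\int_0^\infty X\Lambda'/\Lambda\,dc=\delta$, and \eqref{intZ} follows.

Put $k=(1-z)/z$. Since $1/z=(N-1)\int_0^\infty(1+cz)^{-N}dc$, estimates \eqref{intZ} and \eqref{logs} give
\[
\int k\,d\nu\le e^{-\delta}\int k\,d\nu_0,\qquad\int\log k\,d\eta\ge\int\log k\,d\eta_0-\delta .
\]
By Jensen's inequality $D\ge\int\log k\,d\eta-\log\int k\,d\nu$, with equality in the model by \eqref{beta}. Hence $D\ge D_0$.
\end{proof}

Admissibility is used only in the next lemma.

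\begin{lemma}\label{start}
If $n\ge3$ and the interval is admissible, then $C\le C_0$ in family {\rm(I)} for $r=\frac{n+3}3$.
\end{lemma}

\begin{proof}
Here $s=n+3$ and $\alpha=\frac12$. Put
\[
\varepsilon=\frac{n-3}{n-1},\qquad\gamma=\frac{3(n-1)}{2n}\ge1,\qquad I=\int_0^{\pi/2}\cos^{n+1}\theta\,d\theta=\frac{n\,\omega_n}{2(n+1)\,\omega_{n-1}} .
\]
The maximizer of the model is $U=(1+\rho^2)^{-1/2}$. With $\rho=\cot\theta$ we find $\int U^sdm=\omega_{n-1}I/n$ and $\big(\int U_\psi^rd\psi\big)^3=\omega_{n-1}^{2n/(n-1)}I^3$. Thus
\begin{equation}\label{C0}
C_0=\frac1n\,\omega_{n-1}^{-P'}I^{-2}.
\end{equation}

Let $\phi$ be the normalized maximizer on our interval, so that $h=\phi_\psi^{n/3}$. Define a constant $k>0$, and a continuous angle $\theta=\theta(t)$ increasing from $0$ to $\pi/2$, by the equality of measures
\[
-t^{1-\varepsilon}dh=-k\,\sigma^{1-\varepsilon}dv,\qquad\text{where }\ \sigma=\sin\theta,\quad v=\cos^n\theta .
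\]
Regard $t$ and $h$ as functions of $v\in[0,1]$. Then $h$ vanishes at $v=0$, and $h_v=k(\sigma/t)^{1-\varepsilon}$ is continuous on $[0,1)$. Note that $\int_0^1\sigma\,dv=I$. Let
\[
\mathcal G=\int\phi^{nP'}\sigma^\varepsilon dm,\qquad\mathcal E=\int(\cos\theta)^{2-P}\phi'^Pdm .
\]
By \eqref{EL}, $dm=C\,t^{-n-2}h_v\,dv$. Since $nP'-n-2=1-\varepsilon$, we obtain
\begin{equation}\label{G}
\mathcal G=CkI .
\end{equation}

Next, $\phi'^Pdm=\phi_\psi^{P-1}dt$, so $\mathcal E=\int_0^Tv^{1-\gamma}h^\gamma dt$. The integrand is bounded and tends to $0$ as $v\to0$. Integrating by parts, and using the convexity of $\xi\mapsto\xi^\gamma$,
\[
\mathcal E=\int_0^1t\Big[\gamma\Big(\frac hv\Big)^{\gamma-1}h_v-(\gamma-1)\Big(\frac hv\Big)^\gamma\Big]dv\le\int_0^1t\,h_v^\gamma\,dv=k^\gamma\int_0^1\Big(\frac t\sigma\Big)^{\varepsilon\frac{n-1}n}\sigma\,dv .
\]
As $\nu$ is a probability measure, $1=\int_0^1t\,h_v\,dv=k\int_0^1(t/\sigma)^\varepsilon\sigma\,dv$. H\"older's inequality now gives
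\begin{equation}\label{E}
\mathcal E\le k^{\frac{n-1}{2n}}I^{\frac1n}.
\end{equation}

Finally, apply \eqref{pair1} with $y=\phi$ and $b=\lambda(\phi^n\sigma^{P-2})^{1/(P-1)}$, where $\lambda>0$. Since $P\ge2$, convexity gives
\[
(\phi'^2+b^2)^{P/2}\le(\cos\theta)^{2-P}\phi'^P+(\sin\theta)^{2-P}b^P .
\]
Because $\frac{P-2}{P-1}=\varepsilon$, we get $\lambda\mathcal G\le c_n(\mathcal E+\lambda^P\mathcal G)^2$. Choose $\lambda$ so that $\lambda^P\mathcal G=\mathcal E/n$, and note that $c_n(1+\frac1n)^2=(n\,\omega_{n-1}I)^{-1}$. This yields
\[
\mathcal G\le\frac1n(\omega_{n-1}I)^{-P'}\mathcal E^{\frac{2n}{n-1}}.
\]
When \eqref{G} and \eqref{E} are inserted, $k$ cancels, and we are left with $C\le\frac1n\omega_{n-1}^{-P'}I^{-2}$. This is $C_0$, by \eqref{C0}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{interval}]
Let $r$ vary in a compact interval, in either family. Then $C$ is bounded above and away from $0$. The normalized maximizers are uniformly bounded, and $\phi(L)$ is bounded away from $0$. By \eqref{EL} they are uniformly Lipschitz. On this set of functions $\partial_r\log Q$ is uniformly bounded, so $\log C$ is a Lipschitz function of $r$.

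Fix a value of $r$ at which $\log C$ is differentiable, and let $\phi$ be the corresponding maximizer. As a function of the exponent, $\log C-\log Q(\phi)$ is nonnegative and vanishes at this value. So $(\log C)'=\partial_r\log Q(\phi)$ there. The same is true in the model, where $Q(U)$ is finite and differentiable for nearby exponents. We will use $\int\log t\,d\nu=1+\int\log t\,d\eta$, which is \eqref{two} with $\Phi=t\log t$.

In family (I), $s/r=\frac n{r-1}$, $ds/dr=-\frac n{(r-1)^2}$ and $h=\phi_\psi^{r-1}$. Hence
\[
(\log C)'=\frac{ds}{dr}\int\log t\,d\nu-\frac sr\int\log\phi_\psi\,d\eta=-\frac n{(r-1)^2}\,(1+H).
\]
By Lemma \ref{entropy}, $C/C_0$ is nonincreasing. By Lemma \ref{start}, $C(P)\le C_0(P)$.

In family (II), $ds/dr=s^2/r^2$ and $d\eta/d\nu=C\phi'^r/\phi^s$. Hence
\[
(\log C)'=\frac{s^2}{r^2}\int\log t\,d\nu-\frac sr\int\log\phi'\,d\eta=\frac{s^2}{r^2}+\frac s{r^2}\,(\log C-D).
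\]
By Lemma \ref{entropy}, $\big(\log\frac C{C_0}\big)'\le\frac s{r^2}\log\frac C{C_0}$ almost everywhere. Since $C(P)\le C_0(P)$, Gronwall's lemma gives $C(p)\le C_0(p)=K(n,p)^q$ for $P\le p<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair-sob}]
By approximation we may assume that $u$ is the positive part of a Morse function on $\Omega$ which is negative outside a compact subset. Then $u$ has finitely many positive critical values, and their level sets have measure zero. Let $J\subset(0,\max u)$ be a finite union of closed intervals of regular values. For $t\in J$ define
\[
V(t)=\int_{\{u=t\}}\frac{d\mathcal H^{n-1}}{|\nabla u|},\qquad F(t)^p=\frac1{V(t)}\int_{\{u=t\}}|\nabla u|^{p-1}d\mathcal H^{n-1}.
\]
These functions are continuous and positive on $J$. Let $x(t)=\int_{J\cap[0,t]}F^{-1}$ and $L=x(\max u)$. Let $m$ be the image under $x$ of the measure $V\,dt$ on $J$. Its density is $VF$, so we have a weighted interval.

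This interval is admissible. Indeed, given $y,b$ on $[0,L]$, apply \eqref{pair} to $y(x(u))$ and to the function equal to $b(x(u))$ on $\{u\in J\}$ and to $0$ elsewhere. The gradient of $y(x(u))$ has length $|y'||\nabla u|/F$ on $\{u\in J\}$, and it vanishes elsewhere. The function
\[
\xi\mapsto\big(y'^2\xi^{2/p}+b^2\big)^{P/2}
\]
is concave on $[0,\infty)$, because $p\ge P\ge2$. On the level $\{u=t\}$ the quantity $\xi=|\nabla u|^p/F^p$ has mean $1$ with respect to $d\mathcal H^{n-1}/|\nabla u|$. So \eqref{pair1} follows from the coarea formula and Jensen's inequality.

Now apply Proposition \ref{interval} to the function defined by $\phi(x(t))=|J\cap[0,t]|$, for which $\phi'=F$. We obtain
\[
\Big(\int_{\{u\in J\}}\big|J\cap[0,u]\big|^qd\mu\Big)^{1/q}\le K(n,p)\|\nabla u\|_p .
\]
Letting $J$ exhaust the regular values gives \eqref{eq:eucl}.
\end{proof}

\section{A sharp inequality for pairs of functions}\label{5}

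\begin{theorem}\label{thm:pair}
Let $n\ge2$ and let $\Omega\subseteq M$ be open, with $\diam\Omega<\inj(M)$. Then \eqref{pair} holds for all Lipschitz $y\ge0$ with compact support in $\Omega$ and all bounded Borel $b\ge0$.
\end{theorem}

We will bound the same integral over chords from above and from below. The upper bound is a weighted form of an estimate in \cite{croke}. On $\R^n$ it is the endpoint inequality for the X-ray transform of Drury \cite{drury} and Christ \cite{christ}, whose best constant was found in \cite{drouot}.

\begin{lemma}\label{xray}
For bounded Borel $f\ge0$ on $\Omega$,
\[
\int_{\mathcal C}\Big(\int_\gamma f\,dt\Big)^{n+1}d\gamma\le\frac{2\pi^n\omega_{n-1}}{\omega_n}\Big(\int_\Omega f^Pd\mu\Big)^2 .
\]
\end{lemma}

\begin{proof}
Along a chord, write the equation of normal Jacobi fields as $A''+RA=0$ in a parallel frame. Define $A(s,t)$ as in Section \ref{2}, and let $J=\det A$. We claim that
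\begin{equation}\label{wBK}
\iint_{s<t}f(s)^Pf(t)^PJ(s,t)\,ds\,dt\ge\frac{\omega_n}{2\pi^n\omega_{n-1}}\Big(\int_\gamma f\,dt\Big)^{n+1}.
\end{equation}
By approximation and homogeneity we may assume that $f$ is smooth and positive on the closed chord, with integral $\pi$. Use the parameter $\tau$ with $d\tau=f\,dt$. If $Y''+RY=0$, then $\widetilde Y=f^{1/2}Y$ solves $\widetilde Y_{\tau\tau}+\widetilde R\widetilde Y=0$, where
\[
\widetilde R=f^{-2}R+f^{-3/2}(f^{-1/2})''\,\mathrm{Id}
\]
is symmetric. The normalized solution of the new equation is $\sqrt{f(s)f(t)}\,A(s,t)$. So \eqref{BK}, applied to $\widetilde R$, is exactly \eqref{wBK}.

Now integrate \eqref{wBK} over $\mathcal C$. By \eqref{santalo}, the left-hand side becomes
\[
\int_\Omega f(x)^P\int_{S_xM}\int_{I_v\cap(0,\infty)}f(\gamma_v(t))^PJ_v(0,t)\,dt\,dv\,d\mu(x).
\]
Here $J_v(0,t)\,dt\,dv$ is the volume element in polar coordinates at $x$, and $t<\inj(M)$. So the two inner integrals together are at most $\int_\Omega f^Pd\mu$.
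\end{proof}

For the lower bound, let $G$ be the even function on $(-1,1)$ with
\[
G(0)=1,\qquad G''(\xi)=-n(1-\xi^2)^{-\frac n2-1}.
\]
It is concave, and
\begin{equation}\label{legendre}
G(\xi)-\xi G'(\xi)=(1-\xi^2)^{-n/2}.
\end{equation}

\begin{lemma}\label{dido}
{\rm(a)} For $0\le k<1$, the mean of $G(k\theta_1)$ over $\theta\in\Sp^{n-1}$ is $\sqrt{1-k^2}$.

{\rm(b)} If $y\ge0$ is Lipschitz on $[0,L]$, with $y(0)=y(L)=0$ and $\|y'\|_\infty<1$, then
\[
\int_0^Ly^n\,G(y')\,d\tau\le\frac{L^{n+1}}{(n+1)\pi^n}.
\]
\end{lemma}

\begin{proof}
(a) Call the mean $\overline G(k)$. By \eqref{legendre}, $\overline G-k\overline G{}'$ is the mean of $(1-k^2\theta_1^2)^{-n/2}$. This is the volume of the ellipsoid $\{|x|^2-k^2x_1^2\le1\}$ divided by that of the unit ball, namely $(1-k^2)^{-1/2}$. The function $\sqrt{1-k^2}$ solves the same differential equation, so the difference is a multiple of $k$. Both functions are smooth and even, hence equal.

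(b) Let $\ell=\max y$, which we may assume positive. Where $y>0$ write $y=\ell\sin\theta$ with $0<\theta\le\frac\pi2$, and bound $G(|y'|)$ by the tangent line of $G$ at $\cos\theta$. By \eqref{legendre},
\[
y^nG(y')\le\ell^n-y^n\,|G'(\cos\theta)|\,|y'|,\qquad|G'(\cos\theta)|=n\int_\theta^{\pi/2}\frac{d\vartheta}{\sin^{n+1}\vartheta}.
\]
The function $y$ takes each value in $(0,\ell)$ at least twice. Therefore, by Fubini's theorem,
\[
\int_0^Ly^nG(y')\,d\tau\le\ell^nL-2\ell^{n+1}\int_0^{\pi/2}\sin^n\theta\cos\theta\,|G'(\cos\theta)|\,d\theta=\ell^nL-\frac{n\pi}{n+1}\,\ell^{n+1}.
\]
The right-hand side is largest for $\ell=L/\pi$, where it has the stated value.
\end{proof}

The extremals in (b) are the half-circles $y=\frac L\pi\sin\frac{\pi\tau}L$. On $\R^n$, the function $y=(1+|x|^2)^{-1/2}$ has this form along every line, in the parameter $d\tau=y^2dt$. This is why no loss occurs in the next proof.

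\begin{proof}[Proof of Theorem \ref{thm:pair}]
Replacing $b$ by $b+\e$ and letting $\e\to0$ at the end, we may assume that $b$ is bounded away from zero. Let $f=(|\nabla y|^2+b^2)^{1/2}$, so that $\sup|\nabla y|/f<1$. By Lemma \ref{dido}(a) and \eqref{santalo},
\[
\omega_{n-1}\int_\Omega y^nb\,d\mu=\int_{S\Omega}y^nf\,G\Big(\frac{\langle\nabla y,v\rangle}f\Big)dv=\int_{\mathcal C}\int_\gamma y^nG\Big(\frac{\langle\nabla y,\dot\gamma\rangle}f\Big)f\,dt\,d\gamma .
\]
By \eqref{santalo} again, $y$ is differentiable at almost every point of almost every chord. On such a chord use the parameter $d\tau=f\,dt$. Then $\langle\nabla y,\dot\gamma\rangle/f=dy/d\tau$, the length of the parameter interval is $\int_\gamma f\,dt$, and $y$ vanishes at both ends. Lemma \ref{dido}(b) and Lemma \ref{xray} give
\[
\omega_{n-1}\int_\Omega y^nb\,d\mu\le\frac1{(n+1)\pi^n}\int_{\mathcal C}\Big(\int_\gamma f\,dt\Big)^{n+1}d\gamma\le\frac{2\,\omega_{n-1}}{(n+1)\,\omega_n}\Big(\int_\Omega f^Pd\mu\Big)^2,
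\]
which is \eqref{pair}.
\end{proof}

\section{Optimality of the range of exponents}\label{6}

Our examples contain a region which is almost a hemisphere. Manifolds without conjugate points containing large spherical caps were first constructed by Gulliver \cite{gulliver}. For best Sobolev constants on spherical caps, and the borderline role of the hemisphere, see \cite{bp} and \cite{bps}.

\begin{proof}[Proof of Theorem \ref{counter}]
Let $0<\e<1$. Let $\chi$ be smooth and nonincreasing on $[0,\infty)$, equal to $1$ on $[0,\tau_0]$ for some $\tau_0\in(0,1)$, and supported in $[0,1)$. On $\R^n$ consider
\[
g=\varphi(s)^2ds^2+s^2g_{\Sp^{n-1}},\qquad\varphi(s)=\e+(1-\e)\frac{\chi(s)}{\sqrt{1-s^2}} .
\]
This metric is smooth and complete, and it is a cone for $s\ge1$.

\smallskip\noindent\emph{Step 1: $g$ has no conjugate points.} A geodesic missing the origin lies in a totally geodesic plane through the origin. Let $h>0$ be the minimum of $s$ on it, and measure the polar angle from the point where this is attained. By Clairaut's relation the angle at radius $s$ is $\pm\theta(s,h)$, where
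\[
\theta(s,h)=\int_h^s\frac{h\,\varphi(t)\,dt}{t\sqrt{t^2-h^2}} .
\]
This expression is linear in $\varphi$. For the constant function $1$ it equals $\arccos(h/s)$. For the function equal to $(1-t^2)^{-1/2}$ on $[0,\tau]$ and to $0$ elsewhere, with $\tau<1$, it equals
\[
\arccos\frac{\tan(\arcsin h)}{\tan(\arcsin\min\{s,\tau\})}
\]
if $h<\min\{s,\tau\}$, and $0$ otherwise. Our $\varphi$ is an average of these functions, in which the constant has weight $\e$. Hence $\theta<\frac\pi2$ and $\partial_h\theta<0$ for $s>h$.

Since $\partial_h\theta\neq0$, varying $h$ produces a Jacobi field tangent to the plane whose component normal to the geodesic never vanishes. Rotations produce the Jacobi fields $s\cos\theta\,e_j$, where $e_3,\dots,e_n$ is a parallel frame normal to the plane, and these never vanish either. So the Jacobi equation splits into scalar equations, each having a solution without zeros. By Sturm's theorem there are no conjugate points on the geodesic.

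If a geodesic through the origin had conjugate points, the index form would take negative values on some segment of it. This would persist on nearby geodesics missing the origin, which is impossible. Thus $g$ has no conjugate points, and $\inj(\R^n,g)=\infty$.

\smallskip\noindent\emph{Step 2: proof of {\rm(a)}.} The ball $\{s\le\tau_0\}$ has the same boundary area as the Euclidean ball of radius $\tau_0$. Its volume is larger, since $\varphi>1$ on $(0,\tau_0]$. This settles $p=1$.

Let $1<p<P$, so that $\beta:=\frac{n-1}{p-1}>2$. Define $\rho=\rho(s)$ by
\[
\frac{\rho^{1-\beta}}{\beta-1}=\int_s^\infty\varphi(t)\,t^{-\beta}dt .
\]
Then $\rho^{-\beta}d\rho=\varphi\,s^{-\beta}ds$, and for a function $u=u(\rho)$,
\begin{equation}\label{radial}
\|\nabla u\|_p^p=\omega_{n-1}\int_0^\infty|u'|^p\rho^{n-1}d\rho,\qquad
\|u\|_q^q=\omega_{n-1}\int_0^\infty|u|^q\Big(\frac s\rho\Big)^{n-1+\beta}\rho^{n-1}d\rho .
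\end{equation}
Let $\varphi_*=(1-t^2)^{-1/2}$ for $t<1$, and $\varphi_*=0$ for $t>1$. We have $\int_0^\infty(\varphi_*-1)\,t^{-2}dt=0$, and $\varphi_*-1$ has the sign of $1-t$. Hence $\int_{s_0}^\infty(\varphi_*-1)\,t^{-\beta}dt>0$ for some $s_0\in(0,1)$. Choose $\e$ so small, and $\tau_0>s_0$ so close to $1$, that this remains true with $\varphi$ in place of $\varphi_*$.

Since $\varphi\ge1$ on $[0,s_0]$, there is $c>0$ such that $\rho^{1-\beta}\ge s^{1-\beta}+c$ for $s\le s_0$. Therefore
\[
(s/\rho)^{n-1+\beta}\ge1+c\,\rho^{\beta-1},\qquad\rho\le\rho(s_0).
\]
Let $u_\delta$ be the multiple of $(1+(\rho/\delta)^{p'})^{-\frac{n-p}p}$ whose Euclidean $L^q$ norm is $1$. By \eqref{radial}, $\|\nabla u_\delta\|_p=K(n,p)^{-1}$, and for small $\delta$
\[
\|u_\delta\|_q^q\ge1+c'\delta^{\beta-1}-C\delta^{\frac n{p-1}}>1,
\]
because $\frac n{p-1}>\beta-1$. For small $t>0$ the function $(u_\delta-t)^+$ has compact support and violates \eqref{eq:eucl}.

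\smallskip\noindent\emph{Step 3: proof of {\rm(b)}.} The metric $k^{-2}g$, $k=1,2,\dots$, is isometric to
\[
g_k=\varphi(ks)^2ds^2+s^2g_{\Sp^{n-1}},
\]
which agrees with $g$ for $s\ge1$. Let $R=1+10/\e$, so that the annulus $\{1\le s\le R\}$ has width $10$. Choose a smooth $\mathbb Z^n$-periodic metric on $\R^n$ which contains in each cell a copy of $(\{s\le R\},g)$. Its injectivity radius is positive. Enumerate the cells, and in the $k$-th one replace $g$ by $g_k$.

In the resulting complete manifold, every ball of radius $4$ is isometric to a ball of the periodic metric or to a ball of some $g_k$. By Step 1 the injectivity radius is positive. For large $k$, the $k$-th cell carries a rescaled copy $u_k$ of the function found in (a). The ratio $\|u_k\|_q/\|\nabla u_k\|_p$ is a fixed number $A_0>K(n,p)$, while $\|u_k\|_p/\|u_k\|_q=O(1/k)$. So (b) holds for any $A\in(K(n,p),A_0)$.
\end{proof}

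\section{Proof of Theorems \ref{main} and \ref{local}}\label{7}

If $\diam\Omega<\inj(M)$, then $\Omega$ is bounded and $\Omega\ne M$. So \eqref{eq:eucl} follows from Theorems \ref{thm:pair} and \ref{pair-sob}. If $M$ is simply connected and has no conjugate points, then $\inj(M)=\infty$, and \eqref{eq:eucl} holds on $C_c^\infty(M)$, hence on $W^{1,p}(M)$. This proves Theorem \ref{local}.

Inequality \eqref{eq:main} is invariant under rescaling of the metric, so we may assume $i_0=13$. Then Theorem \ref{local} applies to every ball of radius $6$. Since $p\ge\frac{n+1}2\ge2$, Theorem \ref{main} follows from Theorem \ref{loc-glob}. \qed

\end{document}
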